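\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{fact}[prop]{Fact}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\ff}{\mathcal{F}}
\newcommand{\la}{\mathfrak{a}}
\newcommand{\lh}{\mathfrak{h}}
\newcommand{\lnn}{\mathfrak{n}}
\newcommand{\lp}{\mathfrak{p}}
\newcommand{\ls}{\mathfrak{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\hfill$\diamond$}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

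\title{Counting common perpendiculars in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed non flat manifold of nonpositive curvature, of rank $r$ and volume entropy $h$. We show that the number of homotopy classes of common perpendiculars of length at most $t$ between two compact locally convex subsets of $M$ is $(c+o(1))\,t^{(r-1)/2}e^{ht}$, where $c$ is a product of two skinning masses. For closed totally geodesic submanifolds of a finite volume locally symmetric space of any rank, we characterize the positivity of $c$ by a transversality condition on Lie algebras, which holds for all closed geodesics and closed flats. Under this condition the end points of the perpendiculars equidistribute and, for irreducible lattices, we obtain an error term of smaller exponential order.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
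\tableofcontents

\section{Introduction}

Let $X$ be a Hadamard manifold, let $\Gamma$ be a torsion free discrete group of isometries of $X$ and set $M:=\Gamma\backslash X$. By a \textit{compact locally convex subset} of $M$ we mean a quotient $Y=\Lambda\backslash D$, mapped to $M$ in the natural way, where $D\subset X$ is non empty, closed and convex and $\Lambda<\Gamma$ preserves $D$ and acts co-compactly on it. If $D$ is a complete totally geodesic submanifold, we call $Y$ a \textit{closed totally geodesic submanifold}.

Take two such subsets $Y_\pm=\Lambda_\pm\backslash D_\pm$. Homotopy classes of paths from $Y_-$ to $Y_+$ correspond to double cosets $\Lambda_-\gamma\Lambda_+$, and the shortest paths in the class of $\gamma$ have length
\[
\ell(\gamma):=d(D_-,\gamma D_+).
\]
This length vanishes for finitely many classes. In all the others the shortest paths are \textit{common perpendiculars} of $Y_-$ and $Y_+$. We are interested in the behaviour, as $t\to\infty$, of
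\[
N(t):=\#\lbrace\Lambda_-\gamma\Lambda_+\in\Lambda_-\backslash\Gamma/\Lambda_+:\ \ell(\gamma)\leq t\rbrace.
\]

In negative curvature this problem goes back to Huber \cite{Hub}, Herrmann \cite{Her} and Margulis \cite{Mar}. After the work of many authors, among them Roblin \cite{Rob} and Oh-Shah \cite{OS}, it was solved in general by Parkkonen-Paulin \cite{PP}: the function $N(t)$ is asymptotic to a purely exponential one.

In the presence of flats the known results for lattices require one of the two sets to be a point. For closed manifolds and two points, Knieper \cite{Kn1} determined the order of magnitude of $N(t)$, and Link \cite{Lin} obtained an asymptotic in rank one. In locally symmetric spaces, the case of a point and the orbit of a symmetric subgroup belongs to the work of Duke-Rudnick-Sarnak \cite{DRS} and Eskin-McMullen \cite{EM} (see Eskin-Mozes-Shah \cite{EMS} for other subgroups). To our knowledge no asymptotic was available for a lattice of higher rank when both sets have positive dimension, not even for two closed geodesics. Three things go wrong in this setting.
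\begin{itemize}
\item The orthogonal projection onto $D$ does not extend to the points at infinity lying outside $\partial D$.
\item A class may contain a continuum of perpendiculars, and a small perturbation of $\gamma$ may move their end points arbitrarily far.
\item In higher rank the geodesic flow is not ergodic for the Liouville measure.
\end{itemize}
The purpose of this paper is to count common perpendiculars in all closed nonpositively curved manifolds that are not flat, and in all finite volume locally symmetric spaces of non compact type.

\subsection{Main result for closed manifolds}

The \textit{rank} of $M$ is the minimal dimension of the space of parallel Jacobi fields along a geodesic of $X$. In Subsection \ref{sub skinning} we attach to every compact locally convex subset $Y$ a \textit{skinning measure} $\sigma_Y$. We denote its total mass by $\Vert\sigma_Y\Vert$.

\begin{mainthm}\label{thm A}
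Let $M$ be a closed non flat manifold of nonpositive curvature, of rank $r$ and volume entropy $h$. Skinning measures are finite, and for all compact locally convex subsets $Y_-$ and $Y_+$ one has
\[
\lim_{t\to\infty}\frac{N(t)}{t^{(r-1)/2}\,e^{ht}}=\Vert\sigma_{Y_-}\Vert\,\Vert\sigma_{Y_+}\Vert .
\]
The measure $\sigma_Y$ of $Y=\Lambda\backslash D$ is non zero in each of the following cases:
\begin{enumerate}
\item $D$ is bounded;
\item $r=1$ and $D\neq X$;
\item $X$ has no Euclidean factor and $D$ is a flat (for instance, $Y$ is a closed geodesic).
\end{enumerate}
\end{mainthm}

In higher rank the skinning measure of a submanifold of large codimension may vanish. For symmetric spaces we can say exactly when it does.

\subsection{Main results for locally symmetric spaces}

Let $X$ be a symmetric space of non compact type and rank $r$. Let $G$ be the identity component of its isometry group, and $\mathfrak g=\mathfrak k\oplus\la\oplus\lnn$ an Iwasawa decomposition of its Lie algebra. A ball $B_t\subset X$ of radius $t$ has volume asymptotic to a multiple of $t^{(r-1)/2}e^{ht}$.

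For a complete totally geodesic submanifold $D\subset X$, let $\lh_D\subset\mathfrak g$ be the Lie algebra generated by the infinitesimal transvections along geodesics of $D$. We consider the condition
\begin{equation}\label{T}\tag{T}
\text{there exists } g\in G \text{ such that }\ \lh_D\cap\Ad(g)(\la\oplus\lnn)=\lbrace0\rbrace .
\end{equation}
It holds for every flat, and for the symmetric space of $\mathrm{SO}(p,q)$ inside that of $\mathrm{SL}(p+q,\rr)$. It fails for the symmetric space of $\mathrm{SO}(p,q-1)$ inside that of $\mathrm{SO}(p,q)$ when $p,q\geq2$ (see Example \ref{ex T}).

\begin{mainthm}\label{thm B}
Let $\Gamma<G$ be a torsion free lattice and let $Y_\pm=\Lambda_\pm\backslash D_\pm$ be closed totally geodesic submanifolds of $M$.
\begin{enumerate}
\item If $D_-$ and $D_+$ satisfy \eqref{T}, then
\[
N(t)\sim\kappa(D_-)\,\kappa(D_+)\,\frac{\vol(Y_-)\vol(Y_+)}{\vol(M)}\,\vol(B_t),
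\]
where $\kappa(D)>0$ depends only on $D\subset X$ and is given by \eqref{eq kappa}. The tangent vectors at the two ends of the perpendiculars equidistribute, independently, towards the normalized skinning measures.
\item Otherwise $N(t)=O\big(t^{-1/2}\vol(B_t)\big)$.
\end{enumerate}
\end{mainthm}

The bound in (2) is attained (Example \ref{ex sharp}). In case (1), replacing $\vol(B_t)$ by a volume adapted to the pair gives a much finer estimate.

\begin{mainthm}\label{thm C}
Suppose that $D_-$ and $D_+$ satisfy \eqref{T}. There is a function $\mathcal V(t)$, depending only on $D_\pm\subset X$, with the following property. For every torsion free irreducible lattice $\Gamma<G$ and all closed submanifolds $Y_\pm=\Lambda_\pm\backslash D_\pm$ of $M$, there exists $c>0$ such that
\[
N(t)=\frac{\vol(Y_-)\vol(Y_+)}{\vol(M)}\,\mathcal V(t)+O\big(e^{(h-c)t}\big).
\]
\end{mainthm}

\begin{rem}
When one of the skinning measures vanishes we only obtain upper bounds, and we do not determine the order of $N(t)$. We do not treat non compact submanifolds.\fin
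\end{rem}

\subsubsection{Relation with the work of Parkkonen-Paulin}

For closed negatively curved manifolds Theorem \ref{thm A} is a case of \cite[Theorem 1]{PP}, and our skinning measures agree up to normalization with those of \cite{OS,PP}. In rank one, Theorems \ref{thm B} and \ref{thm C} correspond to the explicit formulas, the equidistribution and the error terms of \cite{PP}. That article also covers non compact sets in pinched negative curvature. Its proof pushes the two normal bundles by the geodesic flow and creates perpendiculars by a closing argument which needs strictly negative curvature. Our proof of Theorem \ref{thm A} makes no such construction.

\subsubsection{Relation with counting results for Anosov groups}

The only asymptotic we know in higher rank with two submanifolds of positive dimension is due to Carvajales \cite{Car}. It concerns the translates of the symmetric space of $\mathrm{SO}(p,q-1)$ under a projective Anosov subgroup of $\mathrm{PSO}(p,q)$. Edwards-Lee-Oh \cite{ELO} count orbits of Anosov groups in general affine symmetric spaces. In \cite{Car} the submanifold is chosen transverse to the whole limit set. The limit set of a lattice is the whole boundary, so the points where transversality fails cannot be avoided.

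\subsection{Outline of the proof}

\subsubsection*{First step}
If $\gamma o\to\xi$ and $\gamma^{-1}o\to\eta$, the convex function $d(x,\gamma y)-d(o,\gamma o)$ converges to the sum of the Busemann functions of $\xi$ and $\eta$. Let $\Omega_D$ be the set of points at infinity whose Busemann function is proper on $D$. This is the stability condition of geometric invariant theory, in the form studied by Kapovich-Leeb-Millson \cite{KLM}. On $\Omega_{D_-}\times\Omega_{D_+}$ the difference $\ell(\gamma)-d(o,\gamma o)$ has a limit. Changing one length for another which differs from it by a function of two boundary points is a device found in \cite{Rob,Sam,Car}.

\subsubsection*{Second step}
We spread a unit mass over each double coset, favouring its short elements. Near a pair $(\xi,\eta)$ outside $\Omega_{D_-}\times\Omega_{D_+}$, a double coset has very many short elements, so each of them receives little mass. The degenerate pairs thus contribute nothing, even if they have positive measure. This reduces Theorem \ref{thm A} to the equidistribution of orbits of points, which we deduce from the theorems of Link \cite{Lin} and Gorodnik-Oh \cite{GO} and from rank rigidity.

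\subsubsection*{Third step}
In a symmetric space, condition \eqref{T} makes the transvection group of $D$ act dissipatively on the Furstenberg boundary. This forces almost every Busemann function to be proper on $D$. A quantitative form of \eqref{T} bounds the Hessian of the distance from below, and allows us to use exponential mixing.

\subsection{Organization of the paper}

Skinning measures are defined in Section \ref{sec skinning}. The general counting result is proved in Section \ref{sec double}. Sections \ref{sec closed}, \ref{sec symmetric} and \ref{sec error} contain the proofs of Theorems \ref{thm A}, \ref{thm B} and \ref{thm C} respectively.

\section{Orbit equidistribution and skinning measures}\label{sec skinning}

In this section we isolate the property of $\Gamma$ that we need and we use it to define skinning measures. For standard facts on nonpositive curvature we refer to \cite{Bal2,BH}.

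\subsection{Notations}

Fix $o\in X$ and write $|g|:=d(o,go)$ for an isometry $g$. Let $\overline X=X\cup\partial X$ be the visual compactification. For $z\in X$ set $b_z:=d(\cdot,z)-d(o,z)$, and for $z\in\partial X$ let $b_z$ be the Busemann function vanishing at $o$. These functions are convex and $1$-Lipschitz, they depend continuously on $z\in\overline X$, and
\begin{equation}\label{eq cocycle}
b_{g\xi}(gx)=b_\xi(x)-b_\xi(g^{-1}o).
\end{equation}
We write $\gamma_n\to(\xi,\eta)$ if $\gamma_no\to\xi\in\partial X$ and $\gamma_n^{-1}o\to\eta\in\partial X$.

\begin{lem}\label{lem limit}
If $\gamma_n\to(\xi,\eta)$, the convex functions $f_n(x,y):=d(x,\gamma_ny)-|\gamma_n|$ converge to $b_\xi(x)+b_\eta(y)$ locally uniformly on $X\times X$.
\end{lem}

\begin{proof}
One has $f_n(x,y)=b_{\gamma_ny}(x)+b_{\gamma_n^{-1}o}(y)$, and $\gamma_ny\to\xi$. The convergence is locally uniform because the $f_n$ are uniformly Lipschitz.
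\end{proof}

We call a function \textit{proper} if it tends to $+\infty$ at infinity. A continuous convex function which is not proper on a closed convex set is bounded above on some ray of that set, issued from any prescribed point.

\begin{lem}\label{lem convex}
Let $f_n\to f$ be continuous convex functions on a closed convex subset of a Hadamard manifold, the convergence being locally uniform. Fix a point $x_0$ of this subset. If $f$ is proper, there are $\eps,A>0$ such that $f_n\geq\eps\,d(x_0,\cdot)-A$ for large $n$. Moreover $\min f_n\to\min f$, and minimizers of $f_n$ accumulate only at minimizers of $f$.
\end{lem}

\begin{proof}
Choose $s$ such that $f\geq f(x_0)+2$ at distance $s$ from $x_0$. For large $n$ one has $f_n\geq f_n(x_0)+1$ there. By convexity $f_n(x)\geq f_n(x_0)+d(x_0,x)/s$ whenever $d(x_0,x)\geq s$. All the assertions follow.
\end{proof}

\subsection{The equidistribution property}

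Given an integer $r\geq1$ and $h>0$, set $V(t):=t^{(r-1)/2}e^{ht}$.

\begin{dfn}
The group $\Gamma$ \textit{equidistributes with parameters $(r,h)$} if there is a finite non zero measure $\mu$ on $\partial X$ such that, weakly on $\overline X\times\overline X$,
\[
\frac1{V(t)}\sum_{|\gamma|\leq t}\delta_{\gamma o}\otimes\delta_{\gamma^{-1}o}\longrightarrow\mu\otimes\mu .
\]
\end{dfn}

We assume this property until the end of Section \ref{sec double}.

\begin{lem}\label{lem weights}
Let $u,w:\Gamma\to\rr$ satisfy $|w|\leq Ce^{-u^2}$ for some $C$. Let $U,W$ be Borel functions on an open set $\mathcal O\subset\partial X\times\partial X$. Suppose that, whenever $\gamma_n\to z$,
\begin{itemize}
\item $u(\gamma_n)\to U(z)$ and $w(\gamma_n)\to W(z)$ if $z\in\mathcal O$;
\item $w(\gamma_n)\to0$ if $z\notin\mathcal O$.
\end{itemize}
Then
\[
\frac1{V(t)}\sum_{|\gamma|+u(\gamma)\leq t}w(\gamma)\longrightarrow\int_{\mathcal O}We^{-hU}\,d(\mu\otimes\mu),
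\]
and the integral is finite.
\end{lem}

\begin{proof}
Since $V(t+s)/V(t)\to e^{hs}$, for every $s_0$ the measures
\[
V(t)^{-1}\textstyle\sum_\gamma\delta_{(\gamma o,\gamma^{-1}o)}\otimes\delta_{|\gamma|-t}
\]
converge weakly on $\overline X\times\overline X\times(-\infty,s_0]$ to $\mu\otimes\mu\otimes he^{hs}ds$. We integrate against them the bounded function $w(\gamma)\one_{s+u(\gamma)\leq0}$. If $(\gamma_n,s_n)\to(z,s)$, its values converge to $W(z)\one_{s+U(z)\leq0}$ when $z\in\mathcal O$ and to $0$ otherwise. The only exceptions are in the null set $\lbrace s=-U(z)\rbrace$. By the extended continuous mapping theorem \cite[Theorem 4.27]{Kal}, the integrals over $\lbrace s\leq s_0\rbrace$ converge.

For $s\geq0$ our function is bounded by $Ce^{-s^2}$, and there are $O(e^{2hs}V(t))$ elements with $|\gamma|\leq t+s$. So the contribution of $\lbrace s>s_0\rbrace$ is small for large $s_0$, uniformly in $t\geq1$. Finally $|W|\leq Ce^{-U^2}$ almost everywhere, hence $We^{-hU}$ is essentially bounded.
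\end{proof}

Let $\alpha\in\Gamma$ and let $F$ be continuous on $\overline X$. Applying the lemma to the identity $\sum_{|\gamma|\leq t}F(\alpha\gamma o)=\sum_{|\alpha^{-1}\gamma|\leq t}F(\gamma o)$, we find that $\mu$ is conformal:
\begin{equation}\label{eq conformal}
d\alpha_*\mu(\xi)=e^{-hb_\xi(\alpha o)}\,d\mu(\xi).
\end{equation}

\subsection{Skinning measures}\label{sub skinning}

For a non empty closed convex set $D\subset X$ define
\[
\Omega_D:=\lbrace\xi\in\partial X:\ b_\xi|_D\text{ is proper}\rbrace
\quad\text{and}\quad
\beta_D(\xi):=\min_Db_\xi\quad(\xi\in\Omega_D).
\]
By Lemma \ref{lem convex} the set $\Omega_D$ is open and $\beta_D$ is continuous.

Let $Y=\Lambda\backslash D$ be a compact locally convex subset. For $\lambda\in\Lambda$, equation \eqref{eq cocycle} gives
\begin{equation}\label{eq beta}
\beta_D(\lambda^{-1}\xi)=\beta_D(\xi)-b_\xi(\lambda o).
\end{equation}
If $\xi$ and $\lambda^{-1}\xi$ lie in a given compact subset of $\Omega_D$, then $b_\xi(\lambda o)$ is bounded, and so is $|\lambda|$ by Lemma \ref{lem convex}. Hence $\Lambda$ acts properly on $\Omega_D$. It acts freely because it has no torsion. By \eqref{eq conformal} and \eqref{eq beta} it preserves the measure $e^{-h\beta_D}\mu|_{\Omega_D}$.

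\begin{dfn}
The \textit{skinning measure} $\sigma_Y$ is the measure on $\Lambda\backslash\Omega_D$ induced by $e^{-h\beta_D}\mu|_{\Omega_D}$.
\end{dfn}

Thus $\sigma_Y\neq0$ if and only if $\Omega_D$ meets the support of $\mu$.

\section{From orbit points to double cosets}\label{sec double}

The following proposition is the core of the paper. We abbreviate $\Omega_\pm:=\Omega_{D_\pm}$ and $\beta_\pm:=\beta_{D_\pm}$. Choose $R>0$ such that $d(o,D_\pm)\leq R/2$ and every point of $D_\pm$ is within $R/2$ of $\Lambda_\pm o$. Then
\begin{equation}\label{eq R}
\ell(\gamma)\leq|\gamma|+R\quad\text{and}\quad\min\lbrace|\gamma'|:\gamma'\in\Lambda_-\gamma\Lambda_+\rbrace\leq\ell(\gamma)+R .
\end{equation}

\begin{prop}\label{prop main}
Skinning measures are finite and
\[
N(t)/V(t)\longrightarrow\Vert\sigma_{Y_-}\Vert\,\Vert\sigma_{Y_+}\Vert .
\]
More generally, let $\Phi$ be a bounded function on $\Lambda_-\backslash\Gamma/\Lambda_+$ and $\Phi_\infty$ a continuous $\Lambda_-\times\Lambda_+$-invariant function on $\Omega_-\times\Omega_+$. Suppose that $\Phi(\gamma_n)\to\Phi_\infty(z)$ whenever $\gamma_n\to z\in\Omega_-\times\Omega_+$. Then
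\[
\frac1{V(t)}\sum_{\Lambda_-\gamma\Lambda_+:\ \ell(\gamma)\leq t}\Phi(\gamma)\longrightarrow\int\Phi_\infty\,d(\sigma_{Y_-}\otimes\sigma_{Y_+}).
\]
\end{prop}

\begin{proof}
Set
\[
u(\gamma):=\ell(\gamma)-|\gamma|,\qquad Q(\gamma):=\sum_{\gamma'\in\Lambda_-\gamma\Lambda_+}e^{-u(\gamma')^2},\qquad w(\gamma):=\frac{e^{-u(\gamma)^2}}{Q(\gamma)}.
\]
The series converges since $\Gamma$ grows exponentially, and $Q\geq e^{-R^2}$ by \eqref{eq R}. The weights $w$ add up to one on each double coset. So the sum in the statement equals
\[
\sum_{\gamma\in\Gamma:\ |\gamma|+u(\gamma)\leq t}w(\gamma)\Phi(\gamma).
\]
We check the hypotheses of Lemma \ref{lem weights} with $\mathcal O:=\Omega_-\times\Omega_+$ and $U(\xi,\eta):=\beta_-(\xi)+\beta_+(\eta)$. Let $\gamma_n\to z=(\xi,\eta)$ and let $f_n$ be as in Lemma \ref{lem limit}. For $\lambda_\pm\in\Lambda_\pm$ one has
\begin{equation}\label{eq shift}
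u(\lambda_-^{-1}\gamma_n\lambda_+)=u(\gamma_n)-f_n(\lambda_-o,\lambda_+o).
\end{equation}

\smallskip
\textit{Suppose that $z\in\mathcal O$.} By Lemma \ref{lem convex} on $D_-\times D_+$, the number $u(\gamma_n)=\min_{D_-\times D_+}f_n$ converges to $U(z)$. Moreover there are $\eps,A>0$ such that for large $n$
\begin{equation}\label{eq linear}
f_n(\lambda_-o,\lambda_+o)\geq\eps(|\lambda_-|+|\lambda_+|)-A .
\end{equation}
The pairs with $\lambda_-^{-1}\gamma_n\lambda_+=\gamma_n$ form a group on which the left side of \eqref{eq linear} vanishes. This group is finite, hence trivial, so $Q(\gamma_n)$ is a sum over $\Lambda_-\times\Lambda_+$. By \eqref{eq beta}, the quantity \eqref{eq shift} converges to $U(\lambda_-^{-1}\xi,\lambda_+^{-1}\eta)$. Inequality \eqref{eq linear} allows us to apply dominated convergence, and we get
\[
w(\gamma_n)\longrightarrow W(z):=e^{-U(z)^2}\Big/\sum_{\lambda\in\Lambda_-\times\Lambda_+}e^{-U(\lambda z)^2}.
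\]

\smallskip
\textit{Suppose that $z\notin\mathcal O$.} We show that $w(\gamma_n)\to0$. Since $w\leq e^{R^2}e^{-u^2}$, it suffices to treat subsequences along which $u(\gamma_n)$ is bounded. Assume that $\xi\notin\Omega_-$. By co-compactness there is a constant $A$ and there are infinitely many $\lambda\in\Lambda_-$ with $b_\xi(\lambda o)\leq A$. For each of them, \eqref{eq R} and \eqref{eq shift} give
\[
u(\gamma_n)-A-1\leq u(\lambda^{-1}\gamma_n)\leq R
\]
for large $n$. The elements $\lambda^{-1}\gamma_n$ are distinct, so $Q(\gamma_n)\to\infty$. If $\eta\notin\Omega_+$ we use the elements $\gamma_n\lambda$, with $\lambda\in\Lambda_+$, in the same way.

\smallskip
By Lemma \ref{lem weights} the limit is $\int_{\mathcal O}\Phi_\infty We^{-hU}d(\mu\otimes\mu)$. The translates of $W$ by $\Lambda_-\times\Lambda_+$ add up to one, so this is the announced integral. Taking $\Phi=1$ and $D_+=\lbrace o\rbrace$, we see that $\Vert\sigma_{Y_-}\Vert\,\Vert\mu\Vert$ is finite.
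\end{proof}

\section{Closed manifolds}\label{sec closed}

Here we show that the fundamental group of every closed non flat manifold of nonpositive curvature equidistributes, and we prove Theorem \ref{thm A}.

\subsection{Rank one manifolds}

\begin{fact}[Link {\cite[Theorem B]{Lin}}]\label{fact link}
If $M$ is closed, non flat and of rank one, then $\Gamma$ equidistributes with parameters $(1,h)$.\fin
\end{fact}

The hypotheses of the cited theorem are the finiteness of the Bowen-Margulis measure and the non arithmeticity of the length spectrum. Both hold for closed manifolds (Knieper \cite{Kn2}, Babillot \cite{Bab}).

\begin{lem}\label{lem rank one}
In this situation, $\Omega_D$ meets $\supp\mu$ for every non empty closed convex set $D\neq X$.
\end{lem}

\begin{proof}
We use three facts from \cite[Section III.3]{Bal2}: the action of $\Gamma$ on $\partial X$ is minimal, it contains a rank one isometry, and the attracting point of such an isometry can be joined to every other point of $\partial X$ by a geodesic.

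The first fact and \eqref{eq conformal} give $\supp\mu=\partial X$. Since $D\neq X$, the closed set $\partial D$ is not all of $\partial X$. By minimality its complement contains the attracting point $\xi$ of a rank one isometry. Every ray of $D$ is asymptotic to a geodesic line coming from $\xi$, so $b_\xi$ tends to $+\infty$ along it. Hence $\xi\in\Omega_D$.
\end{proof}

\subsection{Lattices in semisimple groups}\label{sub lattices}

Let $X=G/K$ be symmetric of non compact type and rank $r$, where $K$ is the stabilizer of $o$. Write $\mathfrak g=\mathfrak k\oplus\lp$ and identify $\lp\supset\la$ with $T_oX$. Let $\la^+$ be the closed Weyl chamber defined by $\lnn$ and let $2\rho\in\la$ be dual to the sum of the positive roots, with multiplicities. Set $h:=\Vert2\rho\Vert$ and $v_\rho:=2\rho/h$.

Every $g\in G$ can be written $g=k\exp(a(g))k'$ with $k,k'\in K$ and $a(g)\in\la^+$. One has $|g|=\Vert a(g)\Vert$ and
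\begin{equation}\label{eq lipschitz}
\Vert a(pgq)-a(g)\Vert\leq|p|+|q|.
\end{equation}
Let $\theta(a)$ be the angle between $a\in\la^+$ and $v_\rho$. In the coordinates $(k,a,k')$ the Haar measure has density proportional to
\begin{equation}\label{eq haar}
\prod_{\alpha>0}\sinh^{m_\alpha}\alpha(a)\leq e^{h\Vert a\Vert\cos\theta(a)}.
\end{equation}
Laplace's method shows that $\vol(B_t)$ is asymptotic to a multiple of $V(t)$. We normalize the Haar measure so that it projects to the Riemannian volume.

The $G$-orbit of the end point of the ray directed by $v_\rho$ is the Furstenberg boundary $\ff=G/P\subset\partial X$. Let $\nu$ be its $K$-invariant probability. The probability invariant under the stabilizer of $x\in X$ is $\nu_x:=e^{-hb_\xi(x)}\nu$.

\begin{fact}[Gorodnik-Oh {\cite[Theorem 1.6]{GO}}]\label{fact GO}
Let $\Gamma<G$ be a lattice and $Z$ the centralizer of $\la$ in $K$. The number of $\gamma=k\exp(a)k'\in\Gamma$ with $|\gamma|\leq t$ is asymptotic to $\vol(B_t)/\vol(M)$, and the pairs $(kZ,Zk')$ equidistribute towards the product of the $K$-invariant probabilities.\fin
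\end{fact}

The $\Gamma$-translates of a small neighbourhood of the identity are disjoint. So \eqref{eq lipschitz} and \eqref{eq haar} give, for every Borel function $\psi\geq0$ on $\la^+$,
\begin{equation}\label{eq packing}
\sum_{\gamma\in\Gamma}\psi(a(\gamma))\leq C\int_{\la^+}\Big(\sup_{\Vert a'-a\Vert\leq1}\psi(a')\Big)e^{h\Vert a\Vert\cos\theta(a)}\,da .
\end{equation}
In particular, the elements with $\theta(a(\gamma))$ larger than a fixed positive number have growth rate less than $h$. As $-v_\rho\in\Ad(K)v_\rho$, Fact \ref{fact GO} then shows that $\Gamma$ equidistributes with parameters $(r,h)$, and that
\begin{equation}\label{eq mu}
\mu=\Vert\mu\Vert\,\nu,\qquad\Vert\mu\Vert^2V(t)\sim\vol(B_t)/\vol(M).
\end{equation}

\subsection{Products and finite extensions}

\begin{lem}\label{lem product}
Suppose that $\Gamma_i$ acts on $X_i$ and equidistributes with parameters $(r_i,h_i)$ and measure $\mu_i$, for $i=1,2$.
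\begin{enumerate}
\item The group $\Gamma_1\times\Gamma_2$ equidistributes with parameters $r=r_1+r_2$ and $h=(h_1^2+h_2^2)^{1/2}$. Its measure is proportional to the image of $\mu_1\otimes\mu_2$ under the map sending $(\xi_1,\xi_2)$ to the point with Busemann function $(h_1b_{\xi_1}+h_2b_{\xi_2})/h$.
\item Let $\Gamma$ act on $\rr^l\times X_2$, preserving the factors. Suppose that it projects onto $\Gamma_2$, with kernel a lattice of translations of $\rr^l$. Then $\Gamma$ equidistributes with parameters $(l+r_2,h_2)$, and its measure is proportional to $\mu_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $F_i>0$ be continuous on $\overline X_i\times\overline X_i$ and set $m_i:=\int F_i\,d(\mu_i\otimes\mu_i)$. Consider the measures on $[0,\infty)$
\[
n_i:=\sum_{\gamma\in\Gamma_i}F_i(\gamma o,\gamma^{-1}o)\,\delta_{|\gamma|}\quad\text{and}\quad n_i':=m_i\,dV_i .
\]
For each $\eps>0$ there is $C$ such that $n_i[0,s]\leq(1+\eps)n_i'[0,s]+C$ for all $s$, and the same holds with $n_i$ and $n_i'$ exchanged. The slices of the quarter disc $Q_t:=\lbrace s_1^2+s_2^2\leq t^2\rbrace$ are initial intervals. Using these inequalities in one variable after the other, we get
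\[
(n_1\otimes n_2)(Q_t)\leq(1+\eps)^2(n_1'\otimes n_2')(Q_t)+O(V_1(t)+V_2(t)),
\]
and the symmetric bound. Laplace's method in polar coordinates gives $(n_1'\otimes n_2')(Q_t)\sim c\,m_1m_2V(t)$, with $c>0$ independent of $F_1,F_2$. The error term is negligible since $h>h_i$.

Hence the normalized counting measures converge on $\overline X_1^{\,2}\times\overline X_2^{\,2}$ to $c\,\mu_1^{\otimes2}\otimes\mu_2^{\otimes2}$. The elements for which $(|\gamma_1|,|\gamma_2|)$ makes an angle larger than a fixed positive number with $(h_1,h_2)$ have growth rate less than $h$. This identifies the limit in $\overline X\times\overline X$.

(2) Each fibre of $\Gamma\to\Gamma_2$ moves the origin of $\rr^l$ through a translate of the lattice. Such a translate has $(c'+o(1))s^l$ points of norm at most $s$, uniformly in the translate. We argue as in (1), with $n_1':=c'\,d(s^l)$, summing first over the fibres. Now $(n_1'\otimes n_2')(Q_t)\sim c\,m_2t^{l/2}V_2(t)$, and the error $O(t^l+V_2(t))$ is negligible. The elements with $s_1\geq\eps t$ have growth rate less than $h_2$, so the limit is carried by $\partial X_2\times\partial X_2$.
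\end{proof}

\begin{lem}\label{lem index}
If a finite index subgroup $\Gamma^*<\Gamma$ equidistributes, so does $\Gamma$, with the same parameters and a proportional measure.
\end{lem}

\begin{proof}
Fix $\alpha\in\Gamma$. If $\gamma_n\to(\xi,\eta)$ then $\gamma_n\alpha\to(\xi,\alpha^{-1}\eta)$ and $|\gamma_n\alpha|-|\gamma_n|\to b_\eta(\alpha o)$. By Lemma \ref{lem weights} for $\Gamma^*$, the coset $\Gamma^*\alpha$ contributes a limit of the form $\mu\otimes\mu_\alpha$. So the limit for $\Gamma$ exists and has the form $\mu\otimes\mu'$. It is symmetric because $|\gamma^{-1}|=|\gamma|$, hence $\mu'$ is proportional to $\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm A}}

The following statement combines the rank rigidity theorem of Ballmann \cite{Bal1} and Burns-Spatzier \cite{BS} with the splitting theorems of Eberlein \cite{Eb1,Eb2,Eb3}.

\begin{fact}\label{fact split}
Let $M$ be closed. Then $X=\rr^l\times X_0\times X_1\times\dots\times X_m$, where $X_0$ is a point or is symmetric of non compact type, and $X_1,\dots,X_m$ are non flat of rank one. A finite index subgroup of $\Gamma$ preserves the factors and acts on $X_0\times\dots\times X_m$ through a product $\Gamma_0\times\dots\times\Gamma_m$ of torsion free co-compact lattices, with kernel a lattice of translations of $\rr^l$. One can take $\Gamma_0$ in the identity component of the isometry group of $X_0$.\fin
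\end{fact}

The rank of $M$ is $l+\operatorname{rank}X_0+m$. As $M$ is not flat, $X\neq\rr^l$. By Fact \ref{fact link}, Subsection \ref{sub lattices} and Lemmas \ref{lem product} and \ref{lem index}, the group $\Gamma$ equidistributes with first parameter the rank of $M$. The second parameter is the growth rate of $\Gamma o$, which is the volume entropy. Proposition \ref{prop main} gives the limit in Theorem \ref{thm A}.

We turn to positivity. In case (1) one has $\Omega_D=\partial X$, and case (2) is Lemma \ref{lem rank one}. In case (3), the projection $D_i$ of $D$ to $X_i$ is a flat or a point, so $D_i\neq X_i$. There is a point $\xi_i\in\Omega_{D_i}\cap\supp\mu_i$. For $i\geq1$ this is Lemma \ref{lem rank one}, and for $i=0$ it follows from Proposition \ref{prop T} and Example \ref{ex T} below. The function $\sum_i(h_i/h)\,b_{\xi_i}$ is proper on $\prod_iD_i\supset D$. By Lemma \ref{lem product} it is the Busemann function of a point of $\supp\mu$. \qed

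\section{Totally geodesic submanifolds of symmetric spaces}\label{sec symmetric}

In this section we prove Theorem \ref{thm B}. We keep the notations of Subsection \ref{sub lattices}.

\subsection{The transversality condition}

Let $D\subset X$ be a complete totally geodesic submanifold and write $\lh:=\lh_D$. If $o\in D$ and $\ls:=T_oD\subset\lp$, then $\lh=\ls\oplus[\ls,\ls]$. This algebra is reductive, with centre $\mathfrak z\subset\ls$. The corresponding connected group $H$ is the product of a connected semisimple group with $\exp(\mathfrak z)$. It is closed and unimodular, and it acts transitively on $D$ with compact stabilizers. Set
\[
\mathcal T_D:=\lbrace gP\in\ff:\ \lh\cap\Ad(g)(\la\oplus\lnn)=\lbrace0\rbrace\rbrace .
\]
The complement of $\mathcal T_D$ is the zero set of a real analytic function, namely a Gram determinant. So $\mathcal T_D$ has full measure if \eqref{T} holds, and is empty otherwise.

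\begin{prop}\label{prop T}
One has $\Omega_D\cap\ff\subset\mathcal T_D$. Conversely, $\nu$-almost every $\xi\in\mathcal T_D$ satisfies $\int_De^{-hb_\xi(x)}dx<\infty$ and belongs to $\Omega_D$.
\end{prop}

The converse rests on the classical link between dissipativity and the convergence of Poisson series (see Kaimanovich \cite{Kai}).

\begin{proof}
We may assume that $o\in D$. Let $\xi=gP$ and suppose that $Z\neq0$ belongs to $\lh\cap\Ad(g)(\la\oplus\lnn)$. The group $\exp(\rr Z)$ fixes $\xi$, so $s\mapsto b_\xi(\exp(sZ)o)$ is linear. The point $\exp(sZ)o$ stays in $D$ and leaves every compact set as $s\to\pm\infty$, because $gANg^{-1}$ acts simply transitively on $X$. Hence $\xi\notin\Omega_D$.

For the converse we work on $G/AN\cong K$, which fibres over $\ff$. We write $\xi$ for the image of $\hat\xi\in G/AN$. The $K$-invariant probability $\hat\nu$ satisfies $g_*\hat\nu=e^{-hb_\xi(go)}\hat\nu$.

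Let $\hat\xi_0$ lie above $\mathcal T_D$. The action of $H$ is locally free at $\hat\xi_0$. So there is a semialgebraic submanifold $\Sigma\ni\hat\xi_0$ such that the action map $H\times\Sigma\to G/AN$ is a local diffeomorphism. In the adjoint representation, connected semisimple subgroups are semialgebraic and $\mathfrak z$ is diagonalizable over $\rr$. The action map is therefore definable in the real field with exponential, which is o-minimal (Wilkie \cite{Wil}). Its fibres are discrete, so their cardinalities are bounded by some $m<\infty$ \cite[Chapter 3]{vdD}.

Let $B\subset H$ be a relatively compact open neighbourhood of the identity. Then $E:=B\Sigma$ is a neighbourhood of $\hat\xi_0$. For every $\hat\xi$, the set $\lbrace g\in H:g\hat\xi\in E\rbrace$ is a union of at most $m$ right translates of $B$. By Fubini's theorem,
\[
\int_E\int_He^{-hb_\xi(go)}\,dg\,d\hat\nu(\hat\xi)=\int_H\hat\nu(g^{-1}E)\,dg\leq m\int_Bdg<\infty .
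\]
Hence $\int_De^{-hb_\xi}<\infty$ for almost every $\xi\in\mathcal T_D$. Since $b_\xi$ is Lipschitz and all unit balls of $D$ have the same volume, this forces $b_\xi$ to be proper on $D$.
\end{proof}

\begin{ex}\label{ex T}
\leavevmode
\begin{itemize}
\item Let $D$ be a flat, so that $\lh\subset\la$ up to conjugation. Let $Z$ be a sum of non zero vectors, one in each negative root space. If $Z'\in\la$ lies in $\Ad(\exp Z)(\la\oplus\lnn)$, then $\exp(\rr Z')$ fixes $\exp(Z)P$. Thus $[Z',Z]=0$ and $Z'=0$. So \eqref{T} holds.
\item The algebra $\mathfrak{so}(p,q)$ of a diagonal form contains no non zero upper triangular matrix. So \eqref{T} holds for $\mathrm{SO}(p,q)\subset\mathrm{SL}(p+q,\rr)$.
\item Condition \eqref{T} implies $\dim G-\dim H\geq\dim X$. This fails for $\mathrm{SO}(p,q-1)\subset\mathrm{SO}(p,q)$ when $p,q\geq2$, since $p+q-1<pq$.\fin
\end{itemize}
\end{ex}

\subsection{Proof of Theorem \ref{thm B}(1)}

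Suppose that $D$ satisfies \eqref{T}. For $\xi\in\Omega_D$ set
\[
e_\xi(x):=e^{-h(b_\xi(x)-\beta_D(\xi))},\qquad\psi(\xi):=\Big(\int_De_\xi(x)\,dx\Big)^{-1}.
\]
By \eqref{eq cocycle}, one has $e_{g\xi}(gx)=e_\xi(x)$ for every $g\in G$ preserving $D$. By Proposition \ref{prop T}, the function $\psi$ is defined and positive almost everywhere. Hence
\begin{equation}\label{eq kappa}
\kappa(D):=\int_{\ff}\psi\,d\nu_x\qquad(x\in D)
\end{equation}
is positive and does not depend on $x$. For a point $\kappa=1$, with the convention that a point has volume one.

Let $Y=\Lambda\backslash D$ be closed, and let $\chi\geq0$ be a smooth compactly supported function on $D$ whose $\Lambda$-translates add up to one. The $\Lambda$-translates of $\xi\mapsto\psi(\xi)\int_D\chi e_\xi$ also add up to one, almost everywhere. Therefore
\[
\Vert\sigma_Y\Vert=\int_D\chi(x)\int_\ff\psi(\xi)e^{-hb_\xi(x)}\,d\mu(\xi)\,dx=\Vert\mu\Vert\,\kappa(D)\vol(Y).
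\]
The asymptotic formula now follows from Proposition \ref{prop main} and \eqref{eq mu}.

We make the equidistribution statement precise. Busemann functions of $X$ are real analytic. If $b_\xi|_D$ had two minimizers, it would be constant on the line through them. So for $\xi\in\Omega_D$ the minimizer $\pi(\xi)$ is unique, and it depends continuously on $\xi$ by Lemma \ref{lem convex}. The unit vector $v(\xi)$ at $\pi(\xi)$ pointing to $\xi$ is normal to $D$. We regard $\sigma_Y$ as a measure on the unit normal bundle of $Y$ by means of $v$.

In each class with $\ell>0$ choose a perpendicular, and let $v_\pm$ be the unit normal vector to $Y_\pm$ pointing along it. Let $\gamma_n\to(\xi,\eta)\in\Omega_-\times\Omega_+$ and lift the chosen perpendiculars to segments $[x_n,\gamma_ny_n]$. By Lemma \ref{lem convex} one has $x_n\to\pi(\xi)$ and $y_n\to\pi(\eta)$. Also $\gamma_ny_n\to\xi$ and $\gamma_n^{-1}x_n\to\eta$. So $(v_-,v_+)$ converges to the image of $(v(\xi),v(\eta))$. Proposition \ref{prop main}, applied to continuous functions of $(v_-,v_+)$, gives
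\[
\frac1{N(t)}\sum_{0<\ell\leq t}\delta_{v_-}\otimes\delta_{v_+}\longrightarrow\frac{\sigma_{Y_-}}{\Vert\sigma_{Y_-}\Vert}\otimes\frac{\sigma_{Y_+}}{\Vert\sigma_{Y_+}\Vert}.
\]
This completes the proof. \qed

\begin{ex}
Let $D$ be a maximal flat in a product of $r$ hyperbolic planes of curvature $-1$. For almost every $\xi$, and for a suitable origin in $D$, one has $e_\xi(x)=\prod_i(\cosh x_i)^{-1}$. Hence $\kappa(D)=\pi^{-r}$. For $r=1$ we recover the formula of \cite{PP} for two closed geodesics on a surface.\fin
\end{ex}

\subsection{Proof of Theorem \ref{thm B}(2)}

By symmetry we may suppose that $D_-$ does not satisfy \eqref{T}, and we take $o\in D_-$. By Proposition \ref{prop T}, no point of $\ff$ lies in $\Omega_-$. We quantify the argument of Proposition \ref{prop main}.

A class with $\ell\leq t$ contains an element $\gamma=k\exp(a)k'$ with $|\gamma|\leq t+R$. We may discard the classes with $|\gamma|<t/2$. Set $\theta:=\theta(a)\leq\pi/2$ and $\xi:=kP$. The function $b_\xi$ is bounded above on a ray $c$ of $D_-$ issued from $o$. Its asymptotic slope along $c$ is $-\cos\angle(\xi,c(\infty))$, where $\angle$ is the angular metric of $\partial X$. So $\angle(\xi,c(\infty))\leq\pi/2$.

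The ray from $o$ through $\gamma o$ ends at angle $\theta$ from $\xi$. Comparison angles between two rays with the same origin do not exceed the angle between their end points \cite[Proposition II.9.8]{BH}. Hence
\[
d(c(s),\gamma o)^2\leq|\gamma|^2+s^2+2s|\gamma|\sin\theta .
\]
It follows that $d(c(s),\gamma o)\leq|\gamma|+2$ for $s\leq s_0:=(\theta+t^{-1/2})^{-1}$.

Approximate the points $c(j(R+1))$, for integers $0\leq j\leq s_0/(R+1)$, by points $\lambda o$ with $\lambda\in\Lambda_-$. We obtain at least $s_0/(R+1)$ distinct elements $\gamma'=\lambda^{-1}\gamma$ of the class, all with $|\gamma'|\leq t+C$. Since $|\lambda|\leq\sqrt t+R$, inequality \eqref{eq lipschitz} gives $\theta\leq\theta(a(\gamma'))+Ct^{-1/2}$. So the sum of $\theta(a(\gamma'))+t^{-1/2}$ over these elements is bounded below by a positive constant. Summing over the classes and using \eqref{eq packing}, we get
\begin{align*}
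N(t)&\leq CV(t/2)+C\sum_{|\gamma'|\leq t+C}\big(\theta(a(\gamma'))+t^{-1/2}\big)\\
&\leq CV(t/2)+C\int_{\Vert a\Vert\leq t+C}\big(\theta(a)+t^{-1/2}\big)e^{h\Vert a\Vert\cos\theta(a)}\,da .
\end{align*}
By Laplace's method this is $O(t^{-1/2}V(t))$. \qed

\begin{ex}\label{ex sharp}
Let $M=S\times S$, where $S$ is a closed hyperbolic surface. Let $Y_-$ be the diagonal and $Y_+=\lbrace(x,y)\rbrace$. Then $N(t)$ is the number of geodesic arcs of $S$ from $x$ to $y$ of length at most $\sqrt2\,t$. It has order $e^{\sqrt2t}$, while $\vol(B_t)$ has order $t^{1/2}e^{\sqrt2t}$.\fin
\end{ex}

\section{The error term}\label{sec error}

The goal of this section is Theorem \ref{thm C}. We follow the smoothing method of \cite{DRS,EM}; the point is to control the end points of the perpendiculars under perturbation. The letters $c,C$ denote positive constants that do not depend on $t$ or on the parameter $\omega$ introduced below, and $t$ is large.

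\subsection{The main term}

For $g\in G$ let $f_g(x,y):=d(x,gy)$ on $D_-\times D_+$, and $\ell(g):=\inf f_g$. Let $G^\circ$ be the set of $g$ for which $f_g$ has exactly one minimizer, denoted by $(x_g,y_g)$.

Consider the image under $g\mapsto(x_g,y_g)$ of the Haar measure of $\lbrace g\in G^\circ:\ell(g)\leq t\rbrace$. It is locally finite and invariant under the transvection groups of $D_-$ and $D_+$. So it equals $\mathcal V(t)\,dx\,dy$ for a number $\mathcal V(t)$, and this defines the function in Theorem \ref{thm C}.

Let $\chi_\pm\geq0$ be smooth compactly supported functions on $D_\pm$ whose $\Lambda_\pm$-translates add up to one. Enlarge $R$ so that their supports lie in the ball $B(o,R)$. Define
\[
F_t(g):=\chi_-(x_g)\chi_+(y_g)\quad\text{if } g\in G^\circ\text{ and }\ell(g)\leq t,
\]
and $F_t(g):=0$ otherwise. This function vanishes for $|g|>t+2R$, and
\begin{equation}\label{eq int F}
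\int_GF_t=\vol(Y_-)\vol(Y_+)\,\mathcal V(t).
\end{equation}
If $\gamma\in\Gamma\cap G^\circ$, the group $\Lambda_-\cap\gamma\Lambda_+\gamma^{-1}$ fixes $x_\gamma$ and is therefore trivial. Hence $\sum_{\gamma\in\Gamma}F_t(\gamma)$ is the number of classes with $\ell\leq t$ that lie in $G^\circ$.

\subsection{An exceptional set}

Fix a closed circular cone $\mathcal C$ around $v_\rho$, contained in the interior of $\la^+$ except for its vertex. It is invariant under the opposition involution. When $a(g)$ is regular and $g=k\exp(a(g))k'$, set $\xi(g):=kP$. For $p,q$ in a compact subset of $G$, $a(g)\in\mathcal C$ and $|g|$ large, one has
\begin{equation}\label{eq flags}
d\big(\xi(pgq),\,p\,\xi(g)\big)\leq Ce^{-c|g|}.
\end{equation}
This is \cite[Lemmas A.4 and A.5]{BPS}, applied to the proximal representations associated with the simple roots.

Extend the norm of $\lp$ to a $K$-invariant Euclidean norm on $\mathfrak g$, and define Lipschitz functions on $\ff$ by
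\[
\Delta_\pm(kP):=\min\lbrace\dist(\Ad(k^{-1})Z,\la\oplus\lnn):\ Z\in\lh_{D_\pm},\ \Vert Z\Vert=1\rbrace\qquad(k\in K).
\]
If $D_\pm$ is a point we set $\Delta_\pm:=1$. Let $L_\pm$ be the intersection of $D_\pm$ with the closed ball of centre $o$ and radius $R+2$, and set $\ell_0(g):=\min_{L_-\times L_+}f_g$.

Let $\omega>0$ be small, and put
\[
\eps:=e^{-\omega t},\qquad\delta:=\eps^{1/4},\qquad G_t:=\lbrace g\in G:|g|\leq t+2R+1\rbrace .
\]
Let $E_t$ be the set of $g\in G_t$ that violate at least one of the following conditions:
\begin{enumerate}
\item[(a)] $|g|\geq t/2$ and $a(g)\in\mathcal C$;
\item[(b)] $\Delta_-(\xi(g))\geq\delta$ and $\Delta_+(\xi(g^{-1}))\geq\delta$;
\item[(c)] $|\ell_0(g)-t|\geq\delta$.
\end{enumerate}

\begin{lem}\label{lem volume}
If $\omega$ is small, $E_t$ has Haar measure $O(e^{(h-c\omega)t})$.
\end{lem}

\begin{proof}
For (a) this follows from \eqref{eq haar}. The function $\Delta_\pm$ dominates the Gram determinant of the map $Z\mapsto\Ad(k^{-1})Z$ modulo $\la\oplus\lnn$. By \eqref{T} this determinant is a non zero real analytic function on the compact connected manifold $K$. Hence $\nu\lbrace\Delta_\pm<\delta\rbrace\leq C\delta^c$, which takes care of (b).

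For (c), let $v\in\la^+$ be a unit vector and let $\zeta$ be the end point of the ray it directs. For $x,y$ in a bounded set, the derivative of $s\mapsto d(x,\exp(sv)y)$ is the inner product at $x$ of the Killing field $v$ with the unit vector pointing to $\exp(sv)y$. As $s\to\infty$ this unit vector tends uniformly to $-\nabla b_\zeta(x)$. Since $b_\zeta\circ\exp(sv)=b_\zeta-s$, the derivative tends uniformly to $1$.

Therefore $s\mapsto\ell_0(k\exp(sv)k')$ increases at rate at least $1/2$ for $s\geq t/2$. On each such ray, (c) fails on a set of length at most $4\delta$. We conclude using \eqref{eq haar}.
\end{proof}

Let $O_\eps$ be a symmetric neighbourhood of the identity in $G$, of radius $\eps$.

\begin{lem}\label{lem hessian}
Let $\omega$ be small, $g\in G_t\setminus E_t$ and $g'\in O_\eps gO_\eps$. The Hessian of $f_{g'}$ is at least $c\delta^2$ on $L_-\times L_+$.
\end{lem}

\begin{proof}
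Write a point of $L_-\times L_+$ as $(x,y)=(po,qo)$, with $p,q$ in a fixed compact set, and let $p^{-1}g'q=k\exp(a)k'$. The segment $[x,g'y]$ lies in the maximal flat $pk\exp(\la)o$. By (a) and \eqref{eq lipschitz}, one has $\alpha(a)\geq c\Vert a\Vert$ for every positive root $\alpha$.

Along the segment the curvature operator is parallel. It vanishes on the directions tangent to the flat, and on the normal directions its eigenvalues are the numbers $-\alpha(a)^2/\Vert a\Vert^2$. Let $J$ be the Jacobi field with boundary values $w_-\in T_xD_-$ and $g'w_+$, where $w_+\in T_yD_+$. Let $J^\perp$ be its component normal to the flat. The second variation formula gives
\[
\operatorname{Hess}f_{g'}(w_-,w_+)\geq\int_0^{\Vert a\Vert}\big(|(J^\perp)'|^2+c|J^\perp|^2\big)\geq c\big(|J^\perp(0)|^2+|J^\perp(\Vert a\Vert)|^2\big).
\]

Let $Z\in\lh_{D_-}\cap\Ad(p)\lp$ be the infinitesimal transvection with value $w_-$ at $x$. The element $pk$ is the product of an element of $K$ with a bounded element of $AN$, and $AN$ normalizes $\la\oplus\lnn$. Hence
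\[
|J^\perp(0)|=\dist(\Ad(pk)^{-1}Z,\la)\geq c\,\Delta_-(pkP)\,|w_-| .
\]
By \eqref{eq flags}, the point $pkP$ is within $C(\eps+e^{-ct})$ of $\xi(g)$. So (b) gives $\Delta_-(pkP)\geq\delta/2$. The other end of the segment is treated in the same way, using $g^{-1}$.
\end{proof}

\begin{lem}\label{lem stable}
For all $g\in G$ and $g'\in O_\eps gO_\eps$ one has
\[
|F_t(g)-F_t(g')|\leq C\delta\,\one_{G_t}(g)+\one_{E_t}(g).
\]
\end{lem}

\begin{proof}
If $g\notin G_t$ both values vanish, and if $g\in E_t$ there is nothing to prove. So let $g\in G_t\setminus E_t$. We may assume that one of the functions $f_g,f_{g'}$ has a minimizer $z$ in $\supp\chi_-\times\supp\chi_+$, as otherwise both values vanish again.

On $L_-\times L_+$ the two functions differ by at most $C\eps=C\delta^4$. By Lemma \ref{lem hessian}, at distance $C'\delta$ from $z$ the first one exceeds its minimum by more than $2C\delta^4$, provided that $C'$ is a large enough constant. By convexity the second one has a minimizer within $C'\delta$ of $z$. Both minimizers are unique, by Lemma \ref{lem hessian} and convexity.

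The minimal values are $\ell_0(g)$ and $\ell_0(g')$. They differ by less than $\delta$, so by (c) they are on the same side of $t$. The lemma follows since $\chi_\pm$ are Lipschitz.
\end{proof}

\subsection{Proof of Theorem \ref{thm C}}

\begin{fact}[Kleinbock-Margulis {\cite[Section 3]{KM}}, Kelmer-Sarnak \cite{KS}]\label{fact mixing}
Let $\Gamma<G$ be an irreducible lattice. There are $c>0$ and a Sobolev norm $\mathcal S$ such that, for all $\varphi\in C_c^\infty(\Gamma\backslash G)$ with $\int\varphi=1$ and all $g\in G$,
\[
\int_{\Gamma\backslash G}\varphi(xg)\varphi(x)\,dx=\frac1{\vol(M)}+O\big(\mathcal S(\varphi)^2e^{-c|g|}\big).
\]
\fin
\end{fact}

Let $\phi\geq0$ be a smooth function of integral one, supported in $O_\eps$, whose derivatives are bounded by powers of $\eps^{-1}$. For a bounded measurable function $F$ on $G$ put
\[
\widetilde F(\gamma):=\iint F(p^{-1}\gamma q)\,\phi(p)\phi(q)\,dp\,dq .
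\]
Suppose that $|F|\leq1$ and that $F$ vanishes outside $G_t$. Apply Fact \ref{fact mixing} to $\varphi(\Gamma x):=\sum_\gamma\phi(\gamma x)$, multiply by $F(g)$ and integrate over $G$. After unfolding we find, for some fixed $m$,
\begin{equation}\label{eq smoothing}
\sum_{\gamma\in\Gamma}\widetilde F(\gamma)=\frac1{\vol(M)}\int_GF+O\big(\eps^{-m}e^{(h-c)t}\big).
\end{equation}

Every class with $\ell\leq t$ contains an element $\gamma$ for which $f_\gamma$ has a minimizer in $\supp\chi_-\times\supp\chi_+$. If $\gamma\notin G^\circ$, Lemma \ref{lem hessian} shows that $O_\eps\gamma O_\eps\subset E_t$, so that $\widetilde{\one_{E_t}}(\gamma)=1$. Together with Lemma \ref{lem stable}, this gives
\[
\Big|N(t)-\sum_\gamma\widetilde{F_t}(\gamma)\Big|\leq C\delta\sum_\gamma\widetilde{\one_{G_t}}(\gamma)+2\sum_\gamma\widetilde{\one_{E_t}}(\gamma).
\]
We apply \eqref{eq smoothing} to the three sums. By \eqref{eq int F} and Lemma \ref{lem volume},
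\[
N(t)=\frac{\vol(Y_-)\vol(Y_+)}{\vol(M)}\,\mathcal V(t)+O\big(e^{-\omega t/4}V(t)+e^{(h-c\omega)t}+e^{(h-c+m\omega)t}\big).
\]
Choosing $\omega$ small finishes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Bab} M. Babillot, \textit{On the mixing property for hyperbolic systems}, Israel J. Math. 129 (2002).

\bibitem{Bal1} W. Ballmann, \textit{Nonpositively curved manifolds of higher rank}, Ann. of Math. 122 (1985).

\bibitem{Bal2} W. Ballmann, \textit{Lectures on spaces of nonpositive curvature}, Birkh\"auser, 1995.

\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino, \textit{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

\bibitem{BH} M. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BS} K. Burns and R. Spatzier, \textit{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES 65 (1987).

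\bibitem{Car} L. Carvajales, \textit{Counting problems for special-orthogonal Anosov representations}, Ann. Inst. Fourier 70 (2020).

\bibitem{vdD} L. van den Dries, \textit{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

\bibitem{DRS} W. Duke, Z. Rudnick and P. Sarnak, \textit{Density of integer points on affine homogeneous varieties}, Duke Math. J. 71 (1993).

\bibitem{Eb1} P. Eberlein, \textit{Isometry groups of simply connected manifolds of nonpositive curvature II}, Acta Math. 149 (1982).

\bibitem{Eb2} P. Eberlein, \textit{A canonical form for compact nonpositively curved manifolds whose fundamental groups have nontrivial center}, Math. Ann. 260 (1982).

\bibitem{Eb3} P. Eberlein, \textit{Euclidean de Rham factor of a lattice of nonpositive curvature}, J. Differential Geom. 18 (1983).

\bibitem{ELO} S. Edwards, M. Lee and H. Oh, \textit{Anosov groups: local mixing, counting and equidistribution}, Geom. Topol. 27 (2023).

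\bibitem{EM} A. Eskin and C. McMullen, \textit{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).

\bibitem{EMS} A. Eskin, S. Mozes and N. Shah, \textit{Unipotent flows and counting lattice points on homogeneous varieties}, Ann. of Math. 143 (1996).

\bibitem{GO} A. Gorodnik and H. Oh, \textit{Orbits of discrete subgroups on a symmetric space and the Furstenberg boundary}, Duke Math. J. 139 (2007).

\bibitem{Her} O. Herrmann, \textit{\"Uber die Verteilung der L\"angen geod\"atischer Lote in hyperbolischen Raumformen}, Math. Z. 79 (1962).

\bibitem{Hub} H. Huber, \textit{Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen}, Math. Ann. 138 (1959).

\bibitem{Kai} V. Kaimanovich, \textit{Hopf decomposition and horospheric limit sets}, Ann. Acad. Sci. Fenn. Math. 35 (2010).

\bibitem{Kal} O. Kallenberg, \textit{Foundations of modern probability}, second edition, Springer, 2002.

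\bibitem{KLM} M. Kapovich, B. Leeb and J. Millson, \textit{Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity}, J. Differential Geom. 81 (2009).

\bibitem{KS} D. Kelmer and P. Sarnak, \textit{Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\rr)$}, J. Eur. Math. Soc. 11 (2009).

\bibitem{KM} D. Kleinbock and G. Margulis, \textit{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem{Kn1} G. Knieper, \textit{On the asymptotic geometry of nonpositively curved manifolds}, Geom. Funct. Anal. 7 (1997).

\bibitem{Kn2} G. Knieper, \textit{The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds}, Ann. of Math. 148 (1998).

\bibitem{Lin} G. Link, \textit{Equidistribution and counting of orbit points for discrete rank one isometry groups of Hadamard spaces}, Tunis. J. Math. 2 (2020).

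\bibitem{Mar} G. Margulis, \textit{Applications of ergodic theory to the investigation of manifolds of negative curvature}, Funct. Anal. Appl. 3 (1969).

\bibitem{OS} H. Oh and N. Shah, \textit{Equidistribution and counting for orbits of geometrically finite hyperbolic groups}, J. Amer. Math. Soc. 26 (2013).

\bibitem{PP} J. Parkkonen and F. Paulin, \textit{Counting common perpendicular arcs in negative curvature}, Ergodic Theory Dynam. Systems 37 (2017).

\bibitem{Rob} T. Roblin, \textit{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem{Sam} A. Sambarino, \textit{Quantitative properties of convex representations}, Comment. Math. Helv. 89 (2014).

\bibitem{Wil} A. Wilkie, \textit{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. 9 (1996).

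\end{thebibliography}

\end{document}
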